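\documentclass[leqno,11pt]{article}

\usepackage{amssymb,amsthm,amsmath}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{example}{Example}

\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\HH}{\mathbf H}
\newcommand{\PP}{\mathbf P}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\begin{center}
\large{\textbf{The Range of the X-ray Transform on a Symmetric Space}}
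\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $M$ be an irreducible simply connected compact symmetric space, not a sphere. The range of the X-ray transform over the shortest closed geodesics of $M$ is shown to be the solution space of an explicit system of differential equations, of second order except for six spaces of low dimension. The same equations describe the range on the noncompact dual of $M$, and a nonlinear form of them describes the range of a nonabelian transform. The proof rests on a recursion between the Fourier coefficients of a function along a geodesic.
\end{abstract}

\section{Introduction}

The lines in $\RR^3$ form a manifold of dimension four, so the line integrals of a function of three variables cannot be prescribed at will. In 1938 John \cite{Jo} found the relation between them. If $\varphi(x,\xi)=\int f(x+t\xi)\,dt$ then
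\begin{equation}\label{eq:john}
\frac{\partial^2\varphi}{\partial x_i\,\partial\xi_j}-\frac{\partial^2\varphi}{\partial x_j\,\partial\xi_i}=0,
\end{equation}
and under natural conditions of homogeneity and decay every solution arises in this way. In this paper we extend John's theorem to the irreducible Riemannian symmetric spaces.

Helgason \cite{He4} lists four main problems for a Radon transform: injectivity, inversion, range and kernel, and applications. On an irreducible simply connected compact symmetric space $M$ the shortest closed geodesics are all conjugate \cite{He1}, and integration over them is the natural analog of Funk's transform. Helgason \cite{He5} inverted it for functions supported in a sufficiently small ball. Klein, Thorbergsson and Verh\'oczki \cite{KTV} proved that it is injective unless $M$ is a sphere. For the noncompact type there are inversion formulas by Helgason \cite{He4} and Rouvi\`ere \cite{Ro}.

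The range is known for spheres and real projective spaces (Grinberg \cite{Gr}, Kakehi \cite{Ka1}) and for real hyperbolic spaces (\cite{BCK}, \cite{Is}). These spaces are projectively flat, so that their geodesics are locally the lines of $\RR^n$. The range theorems for other projective spaces and for Grassmannians (\cite{Gr}, \cite{Ka2}) concern projective subspaces and smaller Grassmannians rather than geodesics. As far as we know, John's theorem has had no counterpart on any irreducible symmetric space of nonconstant curvature, not even on $\PP^2(\CC)$.

Here we treat all these spaces. The tangent of a shortest closed geodesic defines a grading $\fg_{-2}+\dots+\fg_2$ of the Lie algebra, which is reversed by the Cartan involution $Y\to\bar Y$. We prove (Theorem~\ref{th:compact}) that a smooth function $\varphi$ on the space of shortest closed geodesics is an X-ray transform if and only if
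\[
\sum_i(\bar Y_iY_i'-\bar Y_i'Y_i)\,\varphi=0\qquad\text{whenever }\ Y_i,Y_i'\in\fg_1,\quad\sum_i[Y_i,Y_i']=0 .
\]
For six spaces of low dimension, explicit equations of third order are added. The same system characterizes the transforms of the compactly supported functions on the noncompact dual, for the corresponding family of geodesics (Theorem~\ref{th:noncompact}). In rank one this family consists of all geodesics. Together with the known results in constant curvature, this settles the range problem for the X-ray transform on the two-point homogeneous spaces.

The method is not restricted to linear equations. In \S6 we show that the positive definite solutions of a nonlinear matrix version of the system, an analog of the anti-self-dual Yang--Mills equation, correspond bijectively to the positive definite matrix functions on $M$. In \S7 we use the range theorem to solve the analog of Hilbert's fourth problem for the complex and quaternionic projective spaces and the Cayley plane.

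The idea of the proof is to regard $\varphi$ as the zeroth Fourier coefficient of the unknown function along the geodesic, and to construct the other coefficients one at a time. The equations say that the first step is possible, and they reproduce themselves at each later step. For \eqref{eq:john} such a recursion is familiar from twistor theory \cite{MW}; see also \cite{BEGM} for the Funk transform. We use in addition Kostant's theorem \cite{Ko}, an $L^2$ identity of the kind introduced by Guillemin and Kazhdan \cite{GuK}, and Helgason's moment conditions in the plane.

\medskip
\noindent\emph{Notation.} We write $\E$ for $C^\infty$ and $\D$ for $C_c^\infty$. A \emph{cocycle} of a Lie algebra with values in a module is a linear map $b$ with $b([W,W'])=Wb(W')-W'b(W)$.

\section{John's equations on a symmetric space}

Let $\fg=\fk+\fp$ be a Cartan decomposition of a noncompact simple real Lie algebra, with Cartan involution $W\to\bar W$. In the simply connected group with Lie algebra $\fg_c=\fg\otimes\CC$ let $G$, $U$, $K$ be the analytic subgroups corresponding to $\fg$, $\fu=\fk+i\fp$, $\fk$. Then $M=U/K$ is the general irreducible simply connected compact symmetric space and $X=G/K$ is its dual. The origin of each is denoted by $o$. The elements of $\fg_c$ act on functions on $G$ and on $U$ as left invariant complex vector fields. On $U$ the field $\bar W$ $(W\in\fg)$ is the complex conjugate of $W$.

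Let $\fa\subset\fp$ be maximal abelian, $\delta$ the highest restricted root and $H\in\fa$ its coroot, so $\delta(H)=2$. The eigenspaces of $\operatorname{ad}H$ give a grading
\[
\fg=\fg_{-2}+\fg_{-1}+\fg_0+\fg_1+\fg_2,\qquad \bar\fg_k=\fg_{-k},
\]
in which $\fg_2$ is the root space of $\delta$. For $V\ne0$ in $\fg_2$ the elements $V,H,\bar V$ span a copy of $\mathfrak{sl}(2,\RR)$. It follows that $\exp(2\pi iH)=e$, $\exp(\pi iH)\in K$ and $-H\in\Ad(K)H$.

We have $\fg_1=0$ only if $\pm\delta$ are the only roots, that is, if the curvature is constant. \emph{This case is excluded throughout.} Then
\begin{equation}\label{eq:gen}
[\fg_1,\fg_1]=\fg_2 .
\end{equation}
In fact, if $V\in\fg_2$ is orthogonal to $[\fg_1,\fg_1]$ then $[\bar V,\fg_1]=0$, whereas for $V\neq0$ the map $\operatorname{ad}\bar V$ is injective on $\fg_1$. Moreover $\fg_1$ has a basis $(Y_a)$ with
\begin{equation}\label{eq:basis}
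\sum_a[Y_a,\bar Y_a]=-H .
\end{equation}
For a unit root vector $Y$ for $\alpha$ satisfies $[Y,\bar Y]=-\alpha$, when $\fa$ is identified with its dual, and the map $\alpha\to-s_\delta\alpha=\delta-\alpha$ permutes the roots in $\fg_1$ with their multiplicities. So a multiple of an orthonormal basis of root vectors satisfies \eqref{eq:basis}.

Put $\fn=\fg_1+\fg_2$ and $Z_W=W+\bar W$. Let $L$ be the centralizer of $H$ in $K$ and $\fl$ its Lie algebra. Then $\fk=\fl\oplus\{Z_W:W\in\fn\}$. From now on $Y,Y'$ denote elements of $\fg_1$ and $V,V'$ elements of $\fg_2$. We have
\begin{equation}\label{eq:br}
[Z_Y,Z_{Y'}]\in Z_{[Y,Y']}+\fl,\qquad [Z_Y,Z_V]=Z_{[\bar Y,V]},\qquad [Z_V,Z_{V'}]\in\fl .
\end{equation}
By \eqref{eq:gen}, $\fk$ is generated by $\fl$ and the $Z_Y$.

Let $a_t=\exp(itH)$ in the compact case, $a_t=\exp(tH)$ in the noncompact case, and $A=\{a_t\}$. Let $\Xi$ be the space of translates of the geodesic $t\to a_t\cdot o$. The same geodesics, taken with orientation, form the space $\widetilde\Xi=U/LA$, respectively $G/LA$. In the compact case $\Xi$ consists of all closed geodesics of minimal length \cite{He1}. We regard functions on $M$, $X$, $\Xi$ and $\widetilde\Xi$ as functions on the group.

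A function $u$ on the group has \emph{weight} $j$ if $Hu=ju$. Let $\D_j$ be the space of smooth functions of weight $j$ whose support is compact modulo $A$. For $u\in\E(U)$, respectively $u\in\D(G)$, and $j\in\ZZ$ we define $u_j\in\D_j$ by
\[
u_j(g)=\frac1{2\pi}\int_0^{2\pi}u(ga_t)e^{-ijt}\,dt,\qquad\text{respectively}\qquad u_j(g)=\int_\RR u(ga_t)e^{-jt}\,dt .
\]
Then $(Wu)_{j+k}=Wu_j$ for $W\in\fg_k$. Up to a constant factor, which we ignore, the X-ray transform of a function $f$ on $M$ or $X$ is $\widehat f=f_0$. Since $Z_Yf=0$,
\begin{equation}\label{eq:frec}
Yf_j+\bar Yf_{j+2}=0 .
\end{equation}
In the compact case $a_\pi\in L$, so a right $L$-invariant function has only even weights.

We say that $\varphi\in\E(\widetilde\Xi)$ satisfies \emph{John's equations} if the following two conditions hold. The first is
\begin{equation}\label{eq:J1}
\sum_i(\bar Y_iY_i'-\bar Y_i'Y_i)\,\varphi=0\qquad\text{whenever}\quad\sum_i[Y_i,Y_i']=0 .
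\end{equation}
By \eqref{eq:gen} it allows us to define, for each $V=\sum[Y_i,Y_i']$ in $\fg_2$, the function $\varphi^V=\sum(\bar Y_iY_i'-\bar Y_i'Y_i)\varphi$. The second condition is
\begin{equation}\label{eq:J2}
Y\varphi^V=-V\bar Y\varphi,\qquad \bar Y\varphi^V=\bar VY\varphi\qquad(Y\in\fg_1,\ V\in\fg_2).
\end{equation}

These equations express the flatness of a connection. Let $J:\widetilde\Xi\to GL(N,\CC)$ be smooth. We call $J$ \emph{flat} if there is a linear map $\omega$ from $\fk$ to the smooth matrix functions on the group, with
\begin{equation}\label{eq:flat}
\omega(\fl)=0,\qquad\omega(Z_Y)=J^{-1}(YJ),
\end{equation}
such that $Z\to\nabla_Z=Z+\omega(Z)$ is a representation of $\fk$.

\begin{lemma}\label{le:flat}
The function $\varphi$ satisfies John's equations if and only if $e^\varphi$ is flat, that is, if and only if $\fk$ has a cocycle $\omega$ with $\omega(\fl)=0$ and $\omega(Z_Y)=Y\varphi$.
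\end{lemma}

\begin{proof}
By \eqref{eq:br}, the cocycle identity for the pairs $Z_Y,Z_{Y'}$ means that
\[
\omega(Z_V)=V\varphi+\sum_i(\bar Y_iY_i'-\bar Y_i'Y_i)\varphi\qquad\text{for}\quad V=\sum_i[Y_i,Y_i'] .
\]
This defines a linear map $\omega$ exactly when \eqref{eq:J1} holds. The identity for the pair $Z_Y,Z_V$ then reads
\[
[\bar Y,V]\varphi=(Y+\bar Y)(V\varphi+\varphi^V)-(V+\bar V)Y\varphi .
\]
The terms of weight $3$ cancel, and those of weights $1$ and $-1$ give \eqref{eq:J2}. So John's equations are necessary. Suppose they hold. The set of $Z\in\fk$ for which the cocycle identity holds with every $Z'\in\fk$ is a subalgebra, by the Jacobi identity. It contains $\fl$, because $\varphi$ is $L$-invariant, and we have just seen that it contains the $Z_Y$. Hence it is $\fk$.
\end{proof}

We shall need Kostant's theorem (\cite{Ko}, Theorem 5.14). Choose a Cartan subalgebra of $\fg_c$ containing $H$, and simple roots $\alpha_i$ with $\alpha_i(H)\ge0$. By \eqref{eq:gen} each $\alpha_i(H)$ is $0$ or $1$. Let $s_i$ be the simple reflections, $\rho$ half the sum of the positive roots and $E_\lambda$ the finite-dimensional irreducible module with highest weight $\lambda$. The theorem states that \emph{$H^q(\fn_c,E_\lambda)$ is the direct sum of the irreducible $\fg_0$-modules with highest weights $w(\lambda+\rho)-\rho$, where $w$ runs through the Weyl group elements of length $q$ such that every positive root made negative by $w^{-1}$ is a root of $\fn_c$.}

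Let us call the six spaces
\[
\PP^2(\CC),\quad\PP^2(\HH),\quad SU(3)/SO(3),\quad SU(3),\quad Sp(2)/U(2),\quad Sp(2)
\]
and their duals \emph{small}.

\begin{lemma}\label{le:quad}
If the space is not small, then $J$ is flat if and only if
\begin{equation}\label{eq:yang}
\sum_i\Bigl(\bar Y_i(J^{-1}Y_i'J)-\bar Y_i'(J^{-1}Y_iJ)\Bigr)=0\qquad\text{whenever}\quad\sum_i[Y_i,Y_i']=0 .
\end{equation}
In particular \eqref{eq:J1} then implies \eqref{eq:J2}.
\end{lemma}

\begin{proof}
We first show that $\fn$ is defined by its quadratic relations. Write $\fn=\mathcal F/\mathcal R$, with $\mathcal F$ the free Lie algebra on $\fg_1$. By Hopf's formula $\mathcal R/[\mathcal F,\mathcal R]=H_2(\fn)$. By Kostant's theorem with $\lambda=0$ and $w=s_is_j$, the degrees occurring in this space are of the form $1+(s_i\alpha_j)(H)$. So $\mathcal R$ is generated in degree $2$ unless some root of the form $\alpha_j+k\alpha_i$ takes the value $2$ on $H$.

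If $\dim\fg_2=1$, or if $\fg$ is complex, the only root of a simple ideal of $\fg_c$ with the value $2$ is the highest root. It has the form $\alpha_j+k\alpha_i$ only for $A_2$ and $C_2$. This gives five of the small spaces. By \cite{He2}, Ch.~X, Table VI, the remaining algebras are
\[
\mathfrak{su}^*(2n)\ (n\ge3),\qquad\mathfrak{sp}(p,q)\ (p+q\ge3),\qquad\mathfrak e_{6(-26)},\qquad\mathfrak f_{4(-20)} .
\]
In Bourbaki's numbering the indices with $\alpha_i(H)=1$ are $\{2,2n-2\}$, $\{2\}$, $\{1,6\}$ and $\{4\}$, respectively. A root $\alpha_j+k\alpha_i$ with the value $2$ occurs only for $\mathfrak{sp}(2,1)$, which gives $\PP^2(\HH)$.

Now put $P_Y=Z_Y+J^{-1}(YJ)$. If $\sum[Y_i,Y_i']=0$, then $\sum[P_{Y_i},P_{Y_i'}]$ is the sum of an element of $\fl$ and of multiplication by the left side of \eqref{eq:yang}. So flatness implies \eqref{eq:yang}. Conversely assume \eqref{eq:yang}, and let $\fk'$ be the real Lie algebra of operators generated by $\fl$ and the $P_Y$. Note that $[T,P_Y]=P_{[T,Y]}$ for $T\in\fl$. Let $\fk'_d$ be spanned by $\fl$ and the brackets of at most $d$ operators $P_Y$. The graded Lie algebra $\bigoplus_{d\ge1}\fk'_d/\fk'_{d-1}$ is generated by $\fg_1$ and satisfies the quadratic relations of $\fn$. It is therefore a quotient of $\fn$, and
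\[
\dim\fk'\le\dim\fl+\dim\fn=\dim\fk .
\]
Omitting the term of order zero is a homomorphism of $\fk'$ onto $\fk$. It is thus bijective, and its inverse is the required representation.
\end{proof}

\begin{example}
For $\PP^n(\CC)$ we have $\fg_c=\mathfrak{sl}(n+1,\CC)$. Choose the basis so that $H=E_{00}-E_{nn}$ and the involution interchanges the indices $0$ and $n$. Then \eqref{eq:J1} says that $\varphi$ is annihilated by the operators
\[
E_{na}E_{0b}-E_{nb}E_{0a},\qquad E_{a0}E_{bn}-E_{b0}E_{an}\qquad(0<a,b<n)
\]
and by the trace-free part of the matrix $(E_{na}E_{bn}-E_{b0}E_{0a})$. For $n=2$ this is no condition at all, and the system consists of the third order equations \eqref{eq:J2}.
\end{example}

\section{The recursion}

A cocycle $b$ of $\fn$ or of $\bar\fn$ is said to have \emph{weight} $j$ if $b(\fg_k)\subset\D_{j+k}$ for the degrees $k$ in question. Matrix functions are treated entry by entry.

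\begin{lemma}\label{le:low}
Let $J$ be flat. Let $\beta$ be a cocycle of $\fk$ for the representation $\nabla$ such that $\beta(\fl)=0$ and $\beta(Z_Y)\in\D_{j-1}$ for all $Y$. Then $\bar Y\to\beta(Z_Y)$ extends to a cocycle of $\bar\fn$ of weight $j$. If $J=1$, then also $Y\to\beta(Z_Y)$ extends to a cocycle of $\fn$ of weight $j-2$.
\end{lemma}

\begin{proof}
The function $\omega(Z_Y)$ has weight $1$. By \eqref{eq:gen} and \eqref{eq:br}, $\omega(Z_V)$ is a sum of terms of weights $0$ and $2$, and $\beta(Z_V)\in\D_{j-2}+\D_j$. Thus for $W\in\fg_k$, $k=1,2$, the operator $\nabla_{Z_W}$ is the sum of $\bar W$, which lowers weights by $k$, and of terms which do not lower weights. Also $\beta(Z_W)$ has only weights $\ge j-k$. Let $b(\bar W)$ be its term of weight $j-k$. For $W\in\fg_k$, $W'\in\fg_{k'}$ compare the terms of weight $j-k-k'$ in
\[
\beta([Z_W,Z_{W'}])=\nabla_{Z_W}\beta(Z_{W'})-\nabla_{Z_{W'}}\beta(Z_W).
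\]
By \eqref{eq:br} the result is $b([\bar W,\bar W'])=\bar Wb(\bar W')-\bar W'b(\bar W)$. If $J=1$, the terms of highest weight give the second statement in the same way.
\end{proof}

In the compact case the adjoint of $Y$ in $L^2(U)$ is $-\bar Y$. Hence by \eqref{eq:basis}
\begin{equation}\label{eq:energy}
\sum_a\|\bar Y_au\|^2=\sum_a\|Y_au\|^2+j\|u\|^2,\qquad u\in\D_j .
\end{equation}

\begin{lemma}\label{le:solve}
Let $j\ge2$ and let $b$ be a cocycle of $\bar\fn$ of weight $j$. Then there is exactly one $u\in\D_j$ with $\bar Yu=b(\bar Y)$ for all $Y$. The corresponding statement holds for $\fn$ and $j\le-2$.
\end{lemma}

\begin{proof}
\emph{The compact case.} Complex conjugation interchanges the two statements, so we consider $\fn$ and $j\le-2$. The uniqueness follows from \eqref{eq:energy}. Write $\lambda=\sum\lambda_i\varpi_i$ in terms of the fundamental weights. By Kostant's theorem the eigenvalues of $H$ on $H^1(\fn_c,E_\lambda)$ are the numbers
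\[
\lambda(H)-\lambda_i-1,\qquad\text{where }\alpha_i(H)=1 .
\]
Each $\varpi_k(H)$ is nonnegative, and it is an integer because $\exp(2\pi iH)=e$. It is positive for $k=i$, since $\alpha_i$ occurs in $\varpi_i$ with a positive coefficient. Hence $\lambda(H)\ge\lambda_i$ and all the eigenvalues are $\ge-1$.

Consequently each Peter--Weyl component $b^\lambda$ of $b$ has the form $b^\lambda(W)=Wu^\lambda$, with $u^\lambda$ of weight $j$ in the same isotypic subspace. By \eqref{eq:energy}, $\|u^\lambda\|^2\le\sum_a\|b^\lambda(Y_a)\|^2$. These numbers decrease rapidly in $\lambda$, so $u=\sum u^\lambda$ is smooth.

\emph{The noncompact case.} Here the two statements are proved alike. The group $\bar N=\exp\bar\fn$ is a Euclidean space of dimension $\ge3$, and $\bar NA$ is closed in $G$. Let $b$ be supported in $CA$, with $C\subset G$ compact. On each coset $g\bar N$ the cocycle $b$ is a closed $1$-form with compact support, hence the differential of a unique function with compact support. These functions combine to a function $u$ on $G$, and for any fixed $Y\ne0$
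\[
u(g)=-\int_0^\infty b(\bar Y)(g\exp s\bar Y)\,ds .
\]
This shows that $u$ is smooth and has weight $j$. Any solution in $\D_j$ is given by the same formula. Finally let $B\subset\bar N$ be a closed coordinate ball containing the compact set $\bar N\cap C^{-1}CA$. Its complement is connected, so $u(c\bar n)=0$ for $c\in C$, $\bar n\notin B$. As $u$ vanishes outside $C\bar NA$, it is supported in $CBA$.
\end{proof}

\begin{proposition}\label{pr:rec}
A function $\varphi\in\D(\widetilde\Xi)$ satisfies John's equations if and only if there are right $L$-invariant functions $\psi_j\in\D_j$ $(j\in2\ZZ)$ with $\psi_0=\varphi$ and
\begin{equation}\label{eq:rec}
Y\psi_j+\bar Y\psi_{j+2}=0\qquad(Y\in\fg_1).
\end{equation}
The $\psi_j$ are determined by $\varphi$, and
\begin{equation}\label{eq:rec2}
V\psi_j+\bar V\psi_{j+4}=0\qquad(V\in\fg_2).
\end{equation}
\end{proposition}

\begin{proof}
The algebra $\fk$ acts on formal series $\sum u_j$, $u_j\in\D_j$. If the $\psi_j$ exist, the series $\sum\psi_j$ is annihilated by $\fl$ and the $Z_Y$, hence by $\fk$. This gives \eqref{eq:rec2}. The cocycle $\omega(Z)=-Z\sum_{j>0}\psi_j$ vanishes on $\fl$ and has $\omega(Z_Y)=Y\varphi$. All its values are therefore finite sums, and Lemma~\ref{le:flat} gives John's equations.

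Conversely let $\omega$ be as in Lemma~\ref{le:flat}, and suppose $\psi_0,\dots,\psi_j$ have been constructed. The cocycle
\[
\beta(Z)=\omega(Z)+Z(\psi_2+\dots+\psi_j)
\]
vanishes on $\fl$ and has $\beta(Z_Y)=Y\psi_j$. By Lemma~\ref{le:low}, with $J=1$, and Lemma~\ref{le:solve} there is a unique $\psi_{j+2}\in\D_{j+2}$ satisfying \eqref{eq:rec}. Its right translates by $L$ satisfy the same equations, so it is $L$-invariant. For the negative indices we start from the cocycle $Z\varphi-\omega(Z)$, whose value at $Z_Y$ is $\bar Y\varphi$, and use $\fn$ in place of $\bar\fn$.
\end{proof}

\section{The compact case}

\begin{theorem}\label{th:compact}
Let $M$ be an irreducible simply connected compact symmetric space, not a sphere, and $\Xi$ the space of its shortest closed geodesics. The X-ray transform is a bijection of $\E(M)$ onto the space of functions $\varphi\in\E(\Xi)$ satisfying \eqref{eq:J1} and \eqref{eq:J2}. Unless $M$ is small, \eqref{eq:J1} alone characterizes the range. The same holds with $\widetilde\Xi$ in place of $\Xi$.
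\end{theorem}

\begin{proof}
By \eqref{eq:frec} and Proposition~\ref{pr:rec}, $\widehat f$ satisfies John's equations. It determines all $f_j$, hence $f$; this is the injectivity theorem of \cite{KTV}.

Let $\varphi\in\E(\widetilde\Xi)$ be a solution and $(\psi_j)$ the corresponding sequence. By \eqref{eq:rec} and \eqref{eq:energy},
\[
\sum_a\|Y_a\psi_j\|^2=\sum_a\|Y_a\psi_{j+2}\|^2+(j+2)\|\psi_{j+2}\|^2 .
\]
Summing over $j\ge0$, and treating the negative indices in the same way, we get
\begin{equation}\label{eq:est}
\sum_j|j|\,\|\psi_j\|^2\le\sum_a\bigl(\|Y_a\varphi\|^2+\|\bar Y_a\varphi\|^2\bigr).
\end{equation}
If $D$ is a right invariant differential operator on $U$, the sequence $(D\psi_j)$ satisfies \eqref{eq:rec} too. By \eqref{eq:est} the orthogonal series $\sum D\psi_j$ converges in $L^2(U)$. By Sobolev's lemma $f=\sum\psi_j$ therefore converges in $\E(U)$. This function is annihilated by $\fl$ and the $Z_Y$, hence by $\fk$. Since $K$ is connected, $f\in\E(M)$, and $\widehat f=\psi_0=\varphi$. The statement about \eqref{eq:J1} follows from Lemma~\ref{le:quad}.
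\end{proof}

\section{The noncompact case}

\begin{theorem}\label{th:noncompact}
Let $X$ be an irreducible symmetric space of the noncompact type, not a real hyperbolic space. The X-ray transform is a bijection of $\D(X)$ onto the space of functions $\varphi\in\D(\Xi)$ satisfying \eqref{eq:J1} and \eqref{eq:J2}. Unless $X$ is small, \eqref{eq:J1} alone characterizes the range.
\end{theorem}

The $\psi_j$ are now to be the exponential moments of $f$ along a geodesic, and we cannot add them. Instead we pass through a hyperbolic plane. Fix $V\in\fg_2$ with $[V,\bar V]=-H$. The corresponding closed subgroup $S\subset G$ can be identified with $SL(2,\RR)$ so that
\[
H=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad V=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad\bar V=\begin{pmatrix}0&0\\-1&0\end{pmatrix}.
\]
The orbit $\Sigma=S\cdot o$ is a totally geodesic hyperbolic plane.

\begin{lemma}\label{le:plane}
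For $j\in4\ZZ$ let $\chi_j$ be a smooth function of weight $j$ on $S/\{\pm1\}$, with support compact modulo $A$. Assume that $V\chi_j+\bar V\chi_{j+4}=0$ and that $\chi_0$ does not depend on the orientation of the geodesic. Then there is a unique $h\in\D(\Sigma)$ with $h_j=\chi_j$ for all $j\in4\ZZ$. If $\chi_0$ vanishes on the geodesics disjoint from a compact convex set, then $h$ is supported in that set.
\end{lemma}

\begin{proof}
As in \cite{BCK} we use the Klein model $|y|<1$. The geodesic with endpoints $a=e^{i(\vartheta+\alpha)}$, $b=e^{i(\vartheta-\alpha)}$ $(0<\alpha<\pi)$ is the chord
\[
y_1\cos\vartheta+y_2\sin\vartheta=p,\qquad p=\cos\alpha .
\]
Up to constant factors, its arc length element is $(1-p^2)^{1/2}(1-|y|^2)^{-1}$ times the Euclidean one, and the invariant measure on the space of geodesics is $(1-p^2)^{-3/2}dp\,d\vartheta$. So we want to show that $\Phi=(1-p^2)^{-1/2}\chi_0$ is the Euclidean Radon transform of a function in $\D(\RR^2)$. By Helgason's theorem (\cite{He3}, Ch.~I, \S2) this holds for an even smooth $\Phi$ with compact support if and only if
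\begin{equation}\label{eq:mom}
\iint\Phi(\vartheta,p)\,p^ke^{im\vartheta}\,dp\,d\vartheta=0\qquad\text{for }0\le k<|m|,\quad k\equiv m\ (\mathrm{mod}\ 2).
\end{equation}
The function is then unique, and it is supported in every compact convex set such that $\Phi$ vanishes on the lines disjoint from it. Since the hypotheses are preserved by complex conjugation, it suffices to prove \eqref{eq:mom} for $m\ge2$.

Let $n$ be even, $2\le n\le m$. For $s\in S$ let $\sigma_s$ be the M\"obius transformation $s$ followed by the Cayley transformation. Then $a=\sigma_s(0)$ and $b=\sigma_s(\infty)$ are the endpoints of the geodesic $sA\cdot o$. Define smooth functions $c_k$ on $S$ by the Taylor expansion
\[
\sigma_s(w)^{m+n-1}\,\sigma_s'(w)^{1-n}=\sum_{k\ge0}c_k(s)\,w^k ,\qquad c_{-1}=0 .
\]
The one-parameter groups of $H$, $V$, $\bar V$ send $w$ to $e^{2t}w$, $w+t$, $w/(1-tw)$. Hence
\[
Hc_k=2(k+1-n)c_k,\qquad Vc_k=(k+1)c_{k+1},\qquad\bar Vc_k=(k+1-2n)c_{k-1}.
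\]
For odd $k$ put $I_k=\int_{S/A}\chi_{2(n-1-k)}\,c_k$. We can integrate by parts on $S/A$: if $u$ has weight $-2$, the field $uV$ projects to a vector field on $S/A$ with divergence $Vu$, and similarly for $\bar V$. For even $k\ge0$ and $j=2(n-2-k)$ we multiply $V\chi_j+\bar V\chi_{j+4}=0$ by $c_k$ and integrate. This gives
\[
(k+1)I_{k+1}+(k+1-2n)I_{k-1}=0 .
\]
Since $I_{-1}=0$ we obtain $I_{n-1}=0$, so $\chi_0$ annihilates $c_{n-1}$.

For $z=\sigma_s(w)$ we have $dw/w=(a-b)(z-a)^{-1}(z-b)^{-1}dz$. Therefore
\[
c_{n-1}=\operatorname*{Res}_{z=a}\ \frac{(a-b)^n\,z^{m+n-1}}{(z-a)^n(z-b)^n}.
\]
As $n$ is even and $\chi_0$ is symmetric in $a$ and $b$, it annihilates the residue at $b$ too. Expanding at $z=\infty$ we find that the sum of the two residues is
\[
(2i)^n(1-p^2)^{n/2}\,C^n_{m-n}(p)\,e^{im\vartheta},
\]
where the Gegenbauer polynomials are defined by $(1-2pr+r^2)^{-n}=\sum C^n_k(p)r^k$. Thus \eqref{eq:mom} holds with $p^k$ replaced by $(1-p^2)^{n/2-1}C^n_{m-n}(p)$. These $[m/2]$ polynomials have degree $m-2$ and the parity of $m$. Since $C^n_k(1)>0$ they vanish to different orders at $p=1$. So they span the same space as the $[m/2]$ monomials in \eqref{eq:mom}, and \eqref{eq:mom} follows.

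We now have $h\in\D(\Sigma)$ with $h_0=\chi_0$ and with the stated support. The sequences $(h_j)$ and $(\chi_j)$ satisfy the same recursion, and $V$, $\bar V$ are injective on functions with compact support modulo $A$. Hence $h_j=\chi_j$ for all $j\in4\ZZ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:noncompact}]
By the Weierstrass approximation theorem,
\begin{equation}\label{eq:weier}
u\in\D(G),\quad u_j=0\ \text{ for all $j$ in a residue class mod $4$}\quad\Longrightarrow\quad u=0 .
\end{equation}
So \eqref{eq:frec} and Proposition~\ref{pr:rec} show that $\widehat f$ satisfies John's equations and determines $f$.

Let $\varphi\in\D(\Xi)$ be a solution and $(\psi_j)$ the corresponding sequence. Choose a closed ball $B\subset X$ such that $\varphi$ vanishes on the geodesics disjoint from $B$. For $g\in G$ we can, by \eqref{eq:rec2}, apply Lemma~\ref{le:plane} to $\chi_j(s)=\psi_j(gs)$. Let $h^g$ be the resulting function and put $F(g)=h^g(o)$. By uniqueness $F(gs)=h^g(s\cdot o)$, so
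\[
F_j=\psi_j\qquad\text{for }j\equiv0\pmod4 .
\]
The data $\chi_0$ depend smoothly on $g$, with support locally in a fixed compact set of geodesics, so Radon's inversion formula shows that $F$ is smooth. Since $\Sigma\cap g^{-1}B$ is convex, $F(g)=0$ unless $g\cdot o\in B$. Thus $F\in\D(G)$. By \eqref{eq:weier} it is right invariant under $L$. It remains to prove that $Z_YF=0$.

From \eqref{eq:basis} and \eqref{eq:rec} we get $j\psi_j=\sum_a(Y_a^2\psi_{j-2}-\bar Y_a^2\psi_{j+2})$. Hence the function $Q=\sum_a(Y_a^2-\bar Y_a^2)F$ satisfies $Q_j=j\psi_j$ for $j\equiv2\pmod4$. For these $j$ we have $\bar YQ_j=-jYF_{j-2}$, so by \eqref{eq:weier}
\[
\bar YQ=-(H+1)YF .
\]
Applying $u\to u_{-1}$ we find $\bar YQ_0=0$, whence $Q_0=0$. Therefore
\[
F'(g)=\int_{-\infty}^0Q(ga_t)\,dt=-\int_0^\infty Q(ga_t)\,dt
\]
vanishes unless $g\cdot o\in B$. Since $HF'=Q$ we have $F'_j=\psi_j$ for $j\equiv2\pmod4$. Now \eqref{eq:rec} and \eqref{eq:weier} give
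\[
YF+\bar YF'=0,\qquad YF'+\bar YF=0 .
\]
By subtraction, $F-F'$ is annihilated by $Y-\bar Y\in\fp$. For $Y\neq0$ the orbits of this field are unbounded, so $F=F'$ and $Z_YF=0$. Thus $F\in\D(X)$ and $\widehat F=\varphi$.
\end{proof}

\begin{corollary}
If the space is not small, the range in Theorems~\ref{th:compact} and~\ref{th:noncompact} is the null space in $\D(\Xi)$ of a single invariant differential operator of order four.
\end{corollary}

\begin{proof}
Let $P_1,\dots,P_r$ span the space of operators in \eqref{eq:J1}. They preserve weights, so the sum of the integrals of $|P_\nu\varphi|^2$ over $U/A$ or $G/A$ is an invariant Hermitian form on $\D(\Xi)$. Integrating over the compact fibers above $\Xi$ and then by parts, we can write it as $\langle\square\varphi,\varphi\rangle$ with an invariant differential operator $\square$. Then $\square\varphi=0$ if and only if all $P_\nu\varphi$ vanish.
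\end{proof}

\section{A nonabelian X-ray transform}

We return to the compact space $M$. Let $\mathcal P_N$ be the set of positive definite Hermitian $N\times N$ matrices. A smooth loop $|\zeta|=1\to\mathcal P_N$ has a unique factorization
\[
\Psi(\zeta)^*\,J\,\Psi(\zeta),\qquad J\in\mathcal P_N,\quad\Psi(0)=I,
\]
in which $\Psi$ is smooth and invertible on the closed disk and holomorphic inside \cite{GoK}. The factors depend smoothly on the loop (\cite{PS}, \S8.1). For a smooth $f:M\to\mathcal P_N$ and $g\in U$ we apply this to the loop $e^{2it}\to f(ga_t\cdot o)$, and denote the factors by $\Psi^g$ and $J_f(g)$. Then $J_f$ is a smooth function on $\widetilde\Xi$. For $N=1$, $\log J_f$ is the X-ray transform of $\log f$.

\begin{theorem}\label{th:nonab}
Let $M$ be as in Theorem~\ref{th:compact}. The transform $f\to J_f$ is a bijection of $\E(M,\mathcal P_N)$ onto the set of flat functions in $\E(\widetilde\Xi,\mathcal P_N)$. Unless $M$ is small, these are the positive definite solutions of \eqref{eq:yang}.
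\end{theorem}

For $\PP^3(\RR)$ the analog of \eqref{eq:yang} is Yang's form of the anti-self-dual Yang--Mills equation on $\mathbf S^2\times\mathbf S^2$. Its global solutions were described by Mason \cite{Ma}, whose result is the model for this theorem.

\begin{proof}
Given $f$, put $J=J_f$ and $\Psi(g)=\Psi^g(1)$. By uniqueness $\Psi(ga_t)=\Psi^g(e^{2it})$. So $\Psi$ is right $L$-invariant, $\Psi_0=I$, and $\Psi^{\pm1}$ have only nonnegative weights. Hence $R=(Z_Y\Psi)\Psi^{-1}$ has only positive weights. Applying $Z_Y$ to $f=\Psi^*J\Psi$ we get $R^*J+Z_YJ+JR=0$. The terms of positive weight give $R=-J^{-1}(YJ)$, that is,
\begin{equation}\label{eq:lax}
(\bar Y+D_Y)\Psi=0,\qquad\text{where}\quad D_Y=Y+J^{-1}(YJ).
\end{equation}
Thus $J$ is flat, with $\nabla_Z=\Psi\circ Z\circ\Psi^{-1}$. Equation \eqref{eq:lax} amounts to
\begin{equation}\label{eq:laxrec}
\bar Y\Psi_{j+2}=-D_Y\Psi_j\qquad(j=0,2,4,\dots).
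\end{equation}
By \eqref{eq:energy} this determines $\Psi$, and hence $f$, from $J$.

Conversely let $J$ be flat and positive definite. Put $\Psi_0=I$. Suppose that $L$-invariant functions $\Psi_0,\dots,\Psi_j$ satisfying \eqref{eq:laxrec} have been found. The cocycle $\beta(Z)=\nabla_Z(\Psi_0+\dots+\Psi_j)$ has $\beta(Z_Y)=D_Y\Psi_j$. So Lemmas~\ref{le:low} and~\ref{le:solve} provide $\Psi_{j+2}$, which is $L$-invariant by uniqueness.

To sum the $\Psi_j$ we use the inner product $\int_U\Tr(v^*Ju)$, for which the adjoint of $D_Y$ is $-\bar Y$. By \eqref{eq:basis}, $\sum_a[\bar Y_a,D_{Y_a}]$ is the sum of $H$ and of multiplication by a fixed smooth matrix function. So there is a constant $C$ such that the numbers $e_j=\sum_a\|\bar Y_a\Psi_j\|^2$ satisfy
\[
0\le e_{j+2}=\sum_a\|D_{Y_a}\Psi_j\|^2\le e_j-(j-C)\|\Psi_j\|^2 .
\]
Hence $\Psi=\sum\Psi_j$ converges in $L^2(U)$. It satisfies \eqref{eq:lax} as a distribution, and therefore $\nabla_Z\Psi=0$ for all $Z\in\fk$.

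We claim that $\Psi$ is smooth. Identify $T^*U$ with $U\times\fu^*$ by left translation, and suppose $(g,\xi)$ lies in the wave front set of $\Psi$ (\cite{Ho}, Ch.~VIII). The equations $\nabla_Z\Psi=0$ imply $\xi(\fk)=0$. They also show that the right translate of $\Psi$ by $\exp Z$ is obtained from $\Psi$ by multiplication with a smooth invertible matrix function. So the wave front set contains $(gk,\xi\circ\Ad(k))$ for each $k\in K$. On the other hand $\Psi$ has no negative Fourier coefficients for the free action of the circle $A$, so its wave front set lies in the half-space $\xi(iH)\ge0$. Thus $\xi(\Ad(k)iH)\ge0$ for all $k$. The orbit $\Ad(K)H$ is symmetric about $0$ and spans $\fp$. Hence $\xi=0$, a contradiction.

Next we prove that $\Psi$ is invertible. Since $\Tr\omega$ is a cocycle, $\varphi=\log\det J$ satisfies John's equations. By Theorem~\ref{th:compact}, $\varphi=\widehat h$ with $h\in\E(M)$. Let $h_+=\sum_{j>0}h_j$. By \eqref{eq:frec} and \eqref{eq:lax},
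\[
Z_Yh_+=-Y\varphi,\qquad Z_Y\det\Psi=-(Y\varphi)\det\Psi .
\]
So $e^{-h_+}\det\Psi$ is a function on $M$. Its X-ray transform is $1$, whence $\det\Psi=e^{h_+}$. Along each geodesic both sides extend holomorphically to the disk, so the extension of $\Psi$ is invertible there.

Finally $f=\Psi^*J\Psi$ is positive definite and right $L$-invariant, and by \eqref{eq:lax}
\[
Z_Yf=\Psi^*(-\bar YJ+Z_YJ-YJ)\Psi=0 .
\]
Thus $f\in\E(M,\mathcal P_N)$ and $J=J_f$. The last statement of the theorem is Lemma~\ref{le:quad}.
\end{proof}

\section{An application to Hilbert's fourth problem}

Hilbert's fourth problem asks for the metrics on real projective space whose geodesics are the lines. Integral geometry produces them in abundance. The corresponding question for $\PP^n(\CC)$ is raised in \cite{Al}. We show that there the only solutions are the obvious ones. Our Finsler metrics are smooth outside the zero section and need not be reversible.

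\begin{theorem}
Let $M$ be $\PP^n(\CC)$ or $\PP^n(\HH)$, $n\ge2$, or the Cayley plane. Let $F$ be a Finsler metric on $M$ whose oriented geodesics are, up to parametrization, those of the standard metric. Then $F(v)=c|v|+df(v)$ for a constant $c$ and a function $f\in\E(M)$.
\end{theorem}

\begin{proof}
Since the rank is one, $\fg_0=\fl+\RR H$, and $U/L$ is the bundle of tangent vectors of length $|H|$. We regard $F$ as a function on $U/L$. Let $W\in\fg_k$, $k=1,2$, and $P=i(W-\bar W)$, so that $[iH,Z_W]=kP$. Vary the geodesic $ga_t\cdot o$ by the normal field $\eta(t)P$. The speed is unchanged to first order, and the direction of the tangent varies in $U/L$ by $\eta P-k^{-1}\eta'Z_W$. Hence the Euler--Lagrange equation is $kPF+iHZ_WF=0$, or
\begin{equation}\label{eq:EL}
(j+k)\,WF_{j-k}+(j-k)\,\bar WF_{j+k}=0\qquad(j\in\ZZ).
\end{equation}
These equations hold for each Peter--Weyl component of $F$. A smooth limit of exact $1$-forms on $M$ is exact. So it suffices to show that a solution $F$ of \eqref{eq:EL} on $U/L$ which lies in one isotypic subspace has the form $c+Hf$ with $f\in\E(M)$.

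Taking $j=\pm k$ we see that $F_0$ is annihilated by $\fn$ and $\bar\fn$, so it is a constant $c$. Put $u=\sum_{j\ge2}F_j/j$. By \eqref{eq:EL}, $Z_Yu=\bar Yu_2$. Lemma~\ref{le:low} extends $Y\to\bar Yu_2$ to a cocycle of $\fn$ of weight $0$, which is invariant under $\fg_0$. Since $s_i(\lambda+\rho)\ne\rho$, Kostant's theorem shows that its cohomology class vanishes. Hence $\bar Yu_2=-Y\varphi$ for a function $\varphi$ of weight $0$, which we can average over $L$. The cocycle $Z\to-Zu$ shows that $\varphi$ satisfies John's equations. By Theorem~\ref{th:compact}, $\varphi=\widehat f$, and by the uniqueness in Lemma~\ref{le:solve} we have $f_j=u_j$ for $j\ge2$.

The function $c+Hf$ also satisfies \eqref{eq:EL}. After subtracting it we have $F_j=0$ for $j\ge0$. Now \eqref{eq:EL} with $k=2$, $j=0$ gives $VF_{-2}=0$. In a finite-dimensional module for $\mathfrak{sl}(2)$ the operator $V$ is injective on the vectors of negative weight, so $F_{-2}=0$. Finally \eqref{eq:EL} with $k=1$, $j=-3,-5,\dots$ and \eqref{eq:energy} give $F_{-4}=F_{-6}=\dots=0$.
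\end{proof}

\end{document}
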